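# Clique-sums of bounded-genus graphs embed into $L_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all clique-sums of graphs of bounded Euler genus embed into $L_1$ with bounded distortion, for arbitrary edge lengths. This proves the $k$-sum conjecture for planar graphs and for graphs on any fixed surface. It also proves the Gupta–Newman–Rabinovich–Sinclair conjecture whenever the excluded minor can be drawn with one crossing, in particular for $K_5$ and $K_{3,3}$. The recent planar embedding theorem is used as a black box.

## 1. Introduction

Graphs are finite and connected, and may have parallel edges. Nonnegative edge lengths $\ell$ define a shortest-path pseudometric $d$. Let $c_1(G)$ be the least $C$ such that, for every $\ell$, some $L_1$-pseudometric $\rho$ satisfies $d\le\rho\le Cd$. This number equals the multicommodity flow–cut gap of $G$ [LLR, GNRS]. The GNRS conjecture says that $c_1$ is bounded on every family that excludes a minor.

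**Previous results.** Sidiropoulos [S] embedded non-positively curved planar metrics into $L_1$ with constant distortion. Chalopin, Chepoi and Naves [CCN] made that embedding isometric. Constant bounds were also known for series-parallel graphs [GNRS], bounded outerplanarity [CGNRS], $(K_5\setminus e)$-minor-free graphs [CJLV], and 2-sums of a fixed finite family [LP].

The strongest results are in two September 2026 preprints of OpenAI. The first proves the planar embedding conjecture.

**Theorem P [O1].** *There is a constant $D$ such that $c_1(G)\le D$ for every planar graph $G$.*

The second [O2] bounds $c_1$ by a non-explicit function of the treewidth. Combined with [LS], they also bound $c_1$ on each fixed family of almost-embeddable graphs.

Both papers leave clique-sums open. By [LS], what remains of the GNRS conjecture is exactly the *$k$-sum conjecture*: boundedness of $c_1$ is preserved by closure under $k$-clique-sums. To my knowledge, the best bound even for $K_5$-minor-free graphs was Rao's $O(\sqrt{\log n})$ [R].

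**New results.** The *adhesion sets* of a tree decomposition are the intersections of adjacent bags. The *torso* of a bag is the subgraph it induces, with each incident adhesion set made a clique.

**Theorem 1.** *For every $g$ there is $C(g)$ with the following property. If $G$ has a rooted tree decomposition whose torsos have Euler genus at most $g$, then $c_1(G)\le C(g)$.*

*The same holds if we also allow exceptional torsos $H$, subject only to $c_1(H)\le g$, with at most $g$ of them on each root–leaf path.*

The first assertion contains the planar and bounded-treewidth theorems. The second also contains the almost-embeddable case.

**Corollary 2.** *The $L_1$ distortion and the flow–cut gap are bounded on:*

1. *the closure, under clique-sums of all orders, of the graphs of Euler genus at most $g$;*
2. *the $H$-minor-free graphs, for any fixed $H$ that can be drawn in the plane with at most one crossing, such as $K_5$ or $K_{3,3}$.*

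*Proof.* An iterated clique-sum has a tree decomposition whose torsos are subgraphs of the summands. This gives (1). Robertson and Seymour [RS] showed that the graphs in (2) are clique-sums of planar graphs and graphs of treewidth at most some $w(H)$. The latter are clique-sums of graphs on at most $w(H)+1$ vertices, so (1) applies. ∎

The proof also gives the explicit bound $c_1\le 2^{O(k^3\log k)}$ for treewidth $k\ge 2$. We do not prove the full GNRS conjecture: torsos with apices or vortices, nested to unbounded depth, are not covered.

**Method and credit.** Embedding one torso at a time normally loses a constant factor at every level. We avoid this by keeping the cuts on each adhesion set equal to those of a tree. Proposition 4, the main new ingredient, extends such cuts over a surface with no loss in the Lipschitz constant. The extension separates all pairs except those near boundedly many vertices.

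Section 4 handles the remaining pairs. It follows the strategy of [O2], from which I take the particle update, its quadratic invariant, the reservations, and the list of protected anchors. Here the bags are unbounded, a resampling argument replaces the Markov-flow theorem of [CKR], and a finite argument replaces compactness.

Lemma 6 is a coarse differentiation argument in the style of [LR, CJLV]. Partitions adapted to the distance from a set appear in [LN, LS, AFGN].

## 2. Preliminaries

Allowing zero lengths does not change $c_1$, by compactness. The parameter $c_1$ is minor-monotone, and $c_1(K_h)\to\infty$ [LLR]. For standard facts about surfaces see [MT].

**Cut measures.** A *cut measure* $\mu$ on a finite set $V$ gives nonnegative weights to the partitions of $V$ into two nonempty parts. Let $\rho_\mu(x,y)$ be the total weight separating $x$ from $y$. The functions $\rho_\mu$ are exactly the $L_1$-pseudometrics on $V$, and they form a closed convex cone. It suffices to check $\rho_\mu\le d$ on edges. The *trace* $\mu|_A$ is obtained by restricting every cut to $A$ and discarding the trivial ones.

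**Trees.** A metric tree $Y$ includes the interior points of its finitely many edges. A map $\pi:V\to Y$ defines a *tree measure* $\mu_\pi$: cut $Y$ at a point chosen according to length. Its pseudometric is $d_Y(\pi x,\pi y)$. Traces of tree measures are tree measures. We use two standard facts.

* **(T1)** Finitely many pairwise intersecting closed subtrees have a common point. Hence Lipschitz maps into a tree, or into $\mathbb R$, extend to further points with the same constant.
* **(T2)** Two cuts *cross* if all four intersections of their sides are nonempty. A cut measure with no crossing cuts is a tree measure [B]. In particular, every cut measure on at most three points is a tree measure.

**Random functions.** For an integrable random $F:V\to\mathbb R$, put $\rho_F(x,y)=\mathbb E|F(x)-F(y)|$. This is the pseudometric of the expected measure of threshold cuts of $F$. Conversely, a measure $\lambda$ of total mass $\Lambda$ on subsets of $V$ gives the random function $F=\Lambda 1_U$, where $U\sim\lambda/\Lambda$. It has the same pseudometric as $\lambda$, and $\mathbb EF(x)=\lambda\{U\ni x\}$.

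A pseudometric $\rho$ is **$c$-faithful off $Z$** if $\rho\le d$ everywhere and
$$\rho(x,y)\ge c\,d(x,y)\quad\text{whenever}\quad d(x,y)\le c\,d(x,Z).$$
We apply the same term to cut measures and random functions. Constants $c$ always lie in $(0,1)$.

**Padded partitions** [KPR]. There is $\beta=\beta(h)\ge2$, polynomial in $h$, with the following property. For every weighted $K_h$-minor-free graph and every $r>0$, there is a random partition into sets of $d$-diameter at most $r$, such that each closed ball of radius $r/\beta$ lies in one part with probability at least $1/2$.

**Lemma 3.** *Let $G$ be $K_h$-minor-free and $\emptyset\ne Z\subseteq V$.*

*(a) For $0<\theta\le1$ there is a random family of disjoint sets $Q\subseteq V\setminus Z$, with scales $r_Q>0$, such that $\operatorname{diam}Q\le\theta r_Q$ and $d(\cdot,Z)\le4r_Q$ on $Q$. Put $b(x)=d(x,V\setminus Q)$ for $x\in Q$, and $b(x)=0$ if $x$ is in no $Q$. Each $x$ with $d(x,Z)>0$ is **padded** with probability at least $1/6$, meaning that it lies in a set $Q$ with*
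$$d(x,Z)/2\le r_Q\le d(x,Z),\qquad b(x)\ge\theta r_Q/\beta .$$

*(b) For $K\ge1$ there is a random 1-Lipschitz function $\zeta$, vanishing on $Z$, such that $\rho_\zeta(x,y)\ge d(x,Z)/(48\beta K)$ whenever $d(x,Z)\le Kd(x,y)$.*

*Proof.* (a) Choose a random residue class modulo 3. For each $j$ in it, intersect $\{2^{j-1}\le d(\cdot,Z)<2^{j+2}\}$ with a padded partition of diameter $\theta2^j$, and give the parts scale $2^j$. If $2^j\le d(x,Z)<2^{j+1}$, then $j$ is chosen with probability $1/3$. The ball of radius $\theta2^j/\beta$ about $x$ then lies in one part with probability at least $1/2$.

(b) Take $\theta=1/(2K)$ and multiply $b$ on each $Q$ by an independent fair bit. The result is 1-Lipschitz, because $0\le b(x),b(y)\le d(x,y)$ when no $Q$ contains both points. For a pair as in the statement with $x$ padded, $y$ is outside the set containing $x$. The expected difference is then at least $b(x)/2$. ∎

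## 3. Extending a tree measure over a surface

**Proposition 4.** *For all $g,m$ there are $c$ and $m'$ with the following property. Let $H$ be a weighted graph of Euler genus at most $g$, let $A\subseteq V(H)$ with $1\le|A|\le m$, and let $\pi$ be a 1-Lipschitz map from $A$ to a tree. Then some cut measure $\mu$ on $V(H)$ satisfies $\mu|_A=\mu_\pi$ and is $c$-faithful off a set $X\supseteq A$ of at most $m'$ vertices.*

Throughout this section, $V=V(H)$.

### 3.1 From prescribed means to prescribed values

**Lemma 5.** *Let $H$ be $K_h$-minor-free, let $\emptyset\ne Z\subseteq V$, and let $F_0$ be a random function with $\rho_{F_0}\le d$. There is a random function $F$ such that $F=\mathbb EF_0$ on $Z$, $\rho_F\le d$, and*
$$\rho_F(x,y)\ge c\,\rho_{F_0}(x,y)\quad\text{whenever}\quad d(x,y)\le c\,d(x,Z).$$
*Here $c$ depends only on $h$.*

*Proof.* Let $f=\mathbb EF_0$. For $\emptyset\ne U\subsetneq V$, let $\lambda(U)$ be the expected length of the set of $\tau$ with $\{F_0>\tau\}=U$. Put $w(x,y)=\lambda\{U:x\in U,\ y\notin U\}$. Then
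$$w(x,y)+w(y,x)=\rho_{F_0}(x,y),\qquad w(x,y)-w(y,x)=f(x)-f(y).$$

Take the family of Lemma 3(a) with $\theta=1$, and condition on it. Fix a set $Q$, write $r=r_Q$, and choose $x_Q\in Q$. Select each $U$ independently with probability $1-e^{-\lambda(U)/r}$. According to a fair coin, let $U_Q$ be either the union of the selected sets omitting $x_Q$, or the intersection of the selected sets containing $x_Q$. For $x,y\in Q$,
$$\frac{w(x,y)}{4er}\le\Pr(x\in U_Q,\ y\notin U_Q)\le\frac{w(x,y)}r.\tag{1}$$
The upper bound is a union bound. For the lower bound in the union case, we need a selected set that contains $x$ and omits $y,x_Q$, and no selected set that contains $y$ and omits $x_Q$. These events are independent. The second has probability at least $1/e$, since $w(y,x_Q)\le r$. The intersection case is symmetric. Now use $1-e^{-s}\ge s/2$ on $[0,1]$.

Put $p(x)=\Pr(x\in U_Q)$ and $\varepsilon=1/18$. Define
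$$F(x)=f(x)+\varepsilon b(x)\big(1_{U_Q}(x)-p(x)\big)\qquad(x\in Q),$$
and $F=f$ outside the sets $Q$. Then $\mathbb EF=f$, and $F=f$ on $Z$.

Fix $x,y$, and write $\delta=d(x,y)$ and $\Delta=f(x)-f(y)$. Put $W=\varepsilon b(x)(1_{U_Q}(x)-1_{U_Q}(y))$ if both points lie in one $Q$, and $W=0$ otherwise. Within $Q$ we have $b\le4r$, $|b(x)-b(y)|\le\delta$ and $|p(x)-p(y)|\le\delta/r$. In the other case $b(x),b(y)\le\delta$. So always
$$F(x)-F(y)=\Delta+W+\mathcal E,\qquad|\mathcal E|\le5\varepsilon\delta.$$
By (1), $\mathbb E|W|\le4\varepsilon\delta$ and $\mathbb EW_-\le w(y,x)$, where $W_-=\max(-W,0)$.

For the upper bound we may assume $\Delta\ge0$. If $\Delta\le\delta/2$, then $\mathbb E|F(x)-F(y)|\le\delta/2+9\varepsilon\delta=\delta$. Otherwise $\Delta+\mathcal E\ge0$, and
$$\mathbb E|F(x)-F(y)|=\Delta+2\,\mathbb E(F(x)-F(y))_-\le\Delta+2w(y,x)=\rho_{F_0}(x,y)\le\delta .$$

For the lower bound, suppose that $0<\delta\le\varepsilon d(x,Z)/(8\beta)$ and that $x$ is padded. Then $y\in Q$. When $U_Q$ separates the pair,
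$$|F(x)-F(y)|\ge\varepsilon r/\beta-2\delta\ge\varepsilon r/(2\beta).$$
Applying (1) and averaging over the family gives $\rho_F(x,y)\ge\varepsilon\rho_{F_0}(x,y)/(48e\beta)$. ∎

### 3.2 One exact distance

This is the only use of Theorem P.

**Lemma 6.** *If $H$ is planar and $st$ is an edge, some $L_1$-pseudometric satisfies $d/D\le\rho\le d$ and $\rho(s,t)=d(s,t)$.*

*Proof.* Contract the edges of length zero. If this identifies $s$ with $t$, apply Theorem P. Otherwise, replace each edge length by the distance between its ends.

Let $H_0$ be a single edge of length 1. Form $H_{i+1}$ by gluing to every edge of $H_i$ a copy of $H$ along $st$, scaled so that the two lengths agree. Keep the common edge. These graphs are planar, and every copy is isometrically embedded in all later graphs.

On $H_n$, take an $L_1$-pseudometric $\rho$ with $d\le\rho\le Dd$. Let $\lambda_i$ be the maximum of $\rho/d$ over the edges of $H_i$. Then $1\le\lambda_0\le\dots\le\lambda_n\le D$, so $\lambda_{i+1}\le D^{1/n}\lambda_i$ for some $i<n$.

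Restrict $\rho/\lambda_i$ to the copy glued, at step $i+1$, to an edge attaining $\lambda_i$. After undoing the scaling, we get a pseudometric on $H$ that is exact on $s,t$ and lies between $d/D$ and $D^{1/n}d$. Let $n\to\infty$ along a convergent subsequence. ∎

### 3.3 From lines to trees

Write $(u|v)_x=\frac12\big(d(u,x)+d(v,x)-d(u,v)\big)$. For $\mathbf a=(a_1,a_2,a_3)\in A^3$, define
$$e_{\mathbf a}(x)=\max_{i<j}\,(a_i|a_j)_x,\qquad e(x)=\min_{\mathbf a\in A^3}e_{\mathbf a}(x).$$
Thus $e(x)$ is small when $x$ is nearly a median of three points of $A$. Taking $a_1=a_2=a_3$ shows that $e(x)\le d(x,A)$.

**Lemma 7.** *If $H$ has Euler genus at most $g$ and $|A|\le m$, there is $X\supseteq A$ with $|X|\le m+m^3(2g+2)$ and $d(x,X)\le10e(x)$ for all $x$.*

*Proof.* Fix $\mathbf a$ and scan the vertices in nondecreasing order of $e_{\mathbf a}$. Select $x$ if its distances from $a_1,a_2,a_3$ and from all previously selected vertices exceed $10e_{\mathbf a}(x)$. It suffices to show that at most $2g+2$ vertices are selected.

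Let them be $x_1,\dots,x_n$, and put $e_j=e_{\mathbf a}(x_j)$. Then $d(x_j,x_l)>10\max(e_j,e_l)$ for $j\ne l$. Put $\alpha_1=(a_2|a_3)_{a_1}$ and define $\alpha_2,\alpha_3$ symmetrically, so that $\alpha_i+\alpha_{i'}=d(a_i,a_{i'})$ for $i\ne i'$. The identity
$$d(a_1,x)-\alpha_1=(a_1|a_2)_x+(a_1|a_3)_x-(a_2|a_3)_x$$
and its analogues give $|d(a_i,x_j)-\alpha_i|\le2e_j$.

Take a shortest path $P_{ij}$ from $x_j$ to $a_i$. Let $N_j$ consist of the vertices of $P_{1j}\cup P_{2j}\cup P_{3j}$ within distance $2e_j$ of $x_j$. Let $T_i=\bigcup_j(P_{ij}\setminus N_j)$. All these sets are connected, since each $P_{ij}\setminus N_j$ is a subpath containing $a_i$. Each $T_i$ is adjacent to each $N_j$.

The sets $N_j$ are pairwise disjoint. So are the sets $T_i$, because $d(a_i,\cdot)<\alpha_i$ on $T_i$. Finally, suppose $v\in P_{ij}\cap N_l$ with $l\ne j$. Then $d(a_i,v)\ge\alpha_i-4e_l$, so $d(x_j,v)\le2e_j+4e_l$. This gives $d(x_j,x_l)\le2e_j+6e_l$, a contradiction.

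We have found a $K_{3,n}$ minor. Euler's formula gives $n\le2g+2$. ∎

Call $u:A\to\mathbb R$ **$c$-extendable** on $H$ if the following holds for *every* choice of edge lengths making $u$ 1-Lipschitz: some random function equals $u$ on $A$ and is $c$-faithful off $A$.

Given $\pi:A\to Y$ and $s,t\in A$, let $u_{st}(a)$ be the distance from $\pi s$ to the point of the segment $[\pi s,\pi t]$ nearest to $\pi a$.

**Lemma 8.** *Let $H,A,\pi$ be as in Proposition 4, and suppose that every $u_{st}$ is $c$-extendable on $H$. Then some cut measure with trace $\mu_\pi$ on $A$ is $c/(10m^2)$-faithful off the set $X$ of Lemma 7.*

*Proof.* We may assume that all leaves of $Y$ lie in $\pi(A)$.

*One measure for each segment.* Fix $\Pi=[\pi s,\pi t]$, and define the 1-Lipschitz function
$$\eta(z)=\max_{a\in A}\big(d_Y(\pi a,\Pi)-d(a,z)\big).$$
Extend $\pi$ to a 1-Lipschitz map on $V$ satisfying $d_Y(\pi z,\Pi)\le\eta(z)_+$. This inequality holds on $A$, and (T1) lets us add one vertex $z$ at a time. Indeed, for each vertex $v$ already treated, the ball $B_Y(\pi v,d(v,z))$ meets the closed $\eta(z)_+$-neighbourhood of $\Pi$, because $\eta_+$ is 1-Lipschitz.

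Let $q:Y\to Y/\Pi$ contract $\Pi$, and put
$$\ell_\Pi(vw)=\ell(vw)-d_{Y/\Pi}(q\pi v,q\pi w).$$
A distance in $Y$ is the distance in $Y/\Pi$ plus the distance between the projections to $\Pi$. Hence $\ell_\Pi\ge0$, and $u_{st}$ is 1-Lipschitz for the resulting pseudometric $d_\Pi\le d$.

Extend $u_{st}$ for these lengths, and add $\mu_{q\pi}$ to the cut measure of the extension. The sum has trace $\mu_\pi$ on $A$, and gives each edge weight at most $\ell$. Let $\mu$ be the average of these sums over $(s,t)\in A^2$.

*A good segment for each vertex.* Fix $x$, and consider the subtrees
$$Y_a=B_Y\big(\pi a,\ d(a,x)-e(x)\big),\qquad a\in A.$$
If $(a|a')_x\ge e(x)$, then $Y_a$ meets $Y_{a'}$. So no three of them are pairwise disjoint.

It follows that two points suffice to meet them all. To see this, root $Y$ and take the subtree whose top point is deepest. That point lies in every subtree meeting this one, and (T1) applies to the rest. The two points lie on some $\Pi=[\pi s,\pi t]$. For this segment, $\eta(x)\le-e(x)$.

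Follow any path from $x$. Vertices with $\eta\le0$ map into $\Pi$, so edges between them keep their length. If the path reaches a first vertex $v$ with $\eta(v)>0$, its length up to $v$ is at least $\eta(v)+e(x)$, and at most $\eta(v)$ of this is lost. Therefore
$$d_\Pi(x,z)\ge\min\big(e(x),d(x,z)\big)\qquad(z\in V).$$
If $d(x,y)\le c\,d(x,X)/10$, then $d(x,y)\le c\,e(x)$, and so $d_\Pi(x,y)=d(x,y)\le c\,d_\Pi(x,A)$. This segment contributes at least $c\,d(x,y)/m^2$ to $\rho_\mu(x,y)$. ∎

### 3.4 Discs

**Lemma 9.** *Let $H$ be a plane graph whose outer face is bounded by a cycle. Let $A$ be a nonempty set of at most $m$ vertices of that cycle, and let $f:A\to\mathbb R$ be 1-Lipschitz. Then some random function has mean $f$ on $A$ and is $c(m)$-faithful off a set of at most $3m^3$ vertices.*

*Proof.* Give $A$ its cyclic order.

*Step 1: a function $u$ that is nondecreasing along both arcs of $A$ from $s$ to $t$ is $c$-extendable, for an absolute constant $c$.*

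Take any lengths making $u$ 1-Lipschitz. In the outer face, join consecutive vertices $a,a'$ of $A$ by edges of length $|u(a)-u(a')|$. If $s\ne t$, also add an edge $st$ of length $u(t)-u(s)$. The new graph is planar. Its pseudometric $d^+$ keeps $u$ 1-Lipschitz and satisfies
$$\min\big(d(x,y),d(x,A)\big)\le d^+(x,y)\le d(x,y).$$

Apply Lemma 6, or Theorem P if $s=t$. For $a\in A$ we get $\rho(s,a)\le u(a)-u(s)$ and $\rho(a,t)\le u(t)-u(a)$. Both are equalities, because $\rho(s,t)=u(t)-u(s)$. Choosing the side of each cut that omits $s$ gives a random function with pseudometric $\rho$ and mean $\rho(s,\cdot)$. Add $u(s)$ to it, and apply Lemma 5 in $H$ with $Z=A$.

*Step 2: representing $f$ by noncrossing arcs.*

Call a measure $\lambda$ on the arcs of $A$, including $\emptyset$ and $A$, *admissible* if its pseudometric is at most $d$ and $\lambda\{U\ni a\}-f(a)$ is constant on $A$.

To see that one exists, extend $f$ to a 1-Lipschitz function on $V$ and start from its threshold sets $U=\{f>\tau\}$. Replace each $U$ by the sets $V\setminus K'$, where $K$ ranges over the components of $H[U]$ and $K'$ over the components of $H-K$. Their indicators sum to $1_U$ plus a constant, and their edge boundaries partition that of $U$. Each of them is connected and has connected complement, so by planarity it meets $A$ in an arc.

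Among admissible measures of a fixed total mass, maximize $\sum_U\lambda(U)|U|^2$. If two arcs $U,U'$ in the support crossed, we could move equal mass from them to the arcs $U\cap U'$ and $U\cup U'$. This preserves the mean, increases no distance, and increases the objective. So no two cross. By (T2), the cut measure of $\lambda$ is $\mu_\pi$ for a 1-Lipschitz map $\pi$ to a tree.

*Step 3.* Every nontrivial threshold set of $u_{st}$ is an arc containing $t$ but not $s$. So Step 1 applies to $u_{st}$, and Lemma 8 gives a faithful cut measure with trace $\mu_\pi$.

For each of its cuts with nontrivial trace $\{U,A\setminus U\}$, divide the weight between the two sides in the ratio $\lambda(U):\lambda(A\setminus U)$. For the other cuts choose either side. The resulting random function has mean $f$ on $A$, after adding a constant. ∎

### 3.5 Proof of Proposition 4

By Lemma 8, it suffices to show that every $f:A\to\mathbb R$ is $c(g,m)$-extendable on $H$. Fix lengths making $f$ 1-Lipschitz, and contract the edges of length zero. All constants below depend only on $g$ and $m$.

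*Cutting the surface.* Add a constant to $f$ so that $f>\operatorname{diam}H$. Add a vertex $o$, joined to each $a\in A$ by an edge of length $f(a)$. The new graph $H'$ contains $H$ isometrically and has Euler genus at most $g+2m$. The function $d(o,\cdot)$ extends $f$, and we call it $f$ as well.

Embed $H'$ cellularly in a surface of least Euler genus, and take a shortest-path tree rooted at $o$. By the tree–cotree decomposition [E], there is a set $E_0$ of at most $g+2m$ further edges whose union with the tree has an open disc as its complement. Deleting leaves preserves this property. So it holds for the graph $\Gamma$ formed by $E_0$ and the tree paths from $o$ to $A$ and to the ends of $E_0$.

Subdivide each edge of $E_0$ at its point farthest from $o$, if that point is interior. Now $\Gamma$ is a union of boundedly many shortest paths from $o$. Along each of its edges, $f$ changes by exactly the length.

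Cut along $\Gamma$. This gives a plane graph $H^\circ$ whose outer cycle $\mathcal C$ contains two copies of each edge of $\Gamma$. Call a vertex of $\Gamma$ *regular* if it has degree two in $\Gamma$, with one higher and one lower neighbour. Every other vertex is $o$, a vertex of $A$, a vertex on an edge of $E_0$, or a branch vertex of a tree with boundedly many leaves. Their degrees in $\Gamma$ therefore have bounded sum, so the set $A^\circ$ of their copies on $\mathcal C$ has bounded size.

Between consecutive vertices of $A^\circ$, the function $f$ is monotone with slope one along $\mathcal C$. Hence a 1-Lipschitz function that agrees with $f$ on $A^\circ$ agrees with it on all of $\mathcal C$.

*Pairs far from the cut.* Apply Lemma 9 to $H^\circ,A^\circ,f$, obtaining a random function that is faithful off a set $X^\circ$ of bounded size. Its mean is 1-Lipschitz, and so equals $f$ on $\mathcal C$. Lemma 5 now gives a random $F$ that equals $f$ on $\mathcal C$ and is $c$-faithful off $\mathcal C\cup X^\circ$.

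The function $F$ descends to $H'$. There $\rho_F\le d$, because every edge lifts to $H^\circ$. Let $Z$ consist of the vertices of $\Gamma$ and the image of $X^\circ$. Paths avoiding $\Gamma$ lift, and the projection $H^\circ\to H'$ is 1-Lipschitz. So $F$ is $c$-faithful off $Z$ in $H'$.

*The remaining pairs.* The set $Z$ is a union of boundedly many shortest paths, some of them single vertices. Let $r=d(x,y)$, and suppose $d(x,P)\le r/c$ for one of these paths $P$.

* If both points are within $r/8$ of $P$, their distances from an end of $P$ differ by at least $r/2$.
* Otherwise, Lemma 3(b) for the set $P$, with $K=1+1/c$, separates them by a constant multiple of $r$.

Choosing a path and one of these two functions at random, we obtain a random 1-Lipschitz $\zeta$ with $\rho_\zeta\ge c'd$ on all remaining pairs.

With an independent fair sign, $f\pm\zeta$ has mean $f$. Its pseudometric lies between $\rho_\zeta$ and $d$, since $\frac12|v+w|+\frac12|v-w|=\max(|v|,|w|)$. An equal mixture of $F$ and $f\pm\zeta$ therefore has mean $f$ on $A$ and satisfies $c''d\le\rho\le d$ on all pairs. Restrict it to $H$ and apply Lemma 5 with the set $A$. ∎

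## 4. A gluing criterion for arbitrary bags

In this section $G=(V,E)$ is $K_h$-minor-free and has positive lengths. Fix a rooted tree decomposition with nonempty bags $B_t$. Let $S_t$ be the intersection of $B_t$ with its parent bag. At the root, let $S_t$ consist of one vertex of the bag. Assume $|S_t|\le k$ for all $t$.

Let $V_t$ be the union of the bags at or below $t$. If $a$ is an ancestor of $t$ and $x\in V_t$, then every path from $x$ to $S_a$ meets $S_t$. In particular $d(x,S_t)\le d(x,S_a)$.

**Proposition 10.** *Suppose that an $L_1$-pseudometric $\rho_0\le d$ on $V$ satisfies*
$$\rho_0(x,y)\ge c_0\min\big(d(x,y),d(x,S_t)\big)\qquad\text{for all }t\text{ and all }x,y\in B_t.\tag{2}$$
*Then $(V,d)$ embeds into $L_1$ with distortion bounded in terms of $h,k,c_0$.*

### 4.1 Jobs

A *job* is a connected set $J$ of nodes, together with a random 1-Lipschitz function $\zeta_J$ on $V$ that vanishes on $S_a$, where $a$ is the top node of $J$. The functions of different jobs are independent. Put $N=k!+1$.

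**Lemma 11.** *Suppose that each node lies in at most $M$ jobs. Then there are an $L_1$-pseudometric $\rho\le MN^2d$ and random functions $F_J=f_J+\zeta_J$, with $f_J$ independent of $\zeta_J$, such that:*

*(a) if $t\in J$ and $x,y\in B_t$, then $\rho(x,y)\ge\rho_{\zeta_J}(x,y)$;*

*(b) if $t,u\in J$ with $u$ at or below $t$, $z\in B_u$, and $y\notin V_t\setminus S_t$, then*
$$\rho(y,z)\ge\tfrac12\,\mathbb E\min_{q\in S_t}|F_J(z)-F_J(q)|.$$

*Proof.* Colour the jobs greedily, in order of the depth of their tops. An earlier job meeting $J$ contains the top of $J$, so $M$ colours suffice to make each colour class disjoint. We treat one class, with its functions $\zeta_J$ fixed. At the end we take expectations and sum over the classes.

*Particles.* Pass a list of $N$ functions on $V$ down the tree, starting with zeros. At the top node $a$ of a job $J$, two of the functions are nondecreasing along the same linear order of $S_a$. Choose such a pair by a fixed rule, let $f_J$ be its average, and replace the pair by $f_J\pm\zeta_J$. Note that $f_J$ depends only on jobs starting above $a$. Write $F^t_1,\dots,F^t_N$ for the list at $t$, after any update there.

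For $v\ne w$, the slopes $\sigma_i=(F_i(v)-F_i(w))/d(v,w)$ always satisfy
$$\sum_{i\in I}\sigma_i\le\varphi(|I|)\quad\text{for all }I\subseteq[N],\qquad\text{where }\varphi(s)=s(N-s).$$
Indeed, an update affects only sets $I$ containing exactly one member of the pair. For such a set, of size $s$, the new sum is at most $\frac12(\varphi(s-1)+\varphi(s+1))+1=\varphi(s)$. So every function in every list is $N$-Lipschitz.

*A random cut.* Choose $R$ greater than three times every $|F^t_i(v)|$. For $\omega\subseteq S_t$, define the interval
$$I^t_i(\omega)=\big\{\tau\in[-R,R]:\{q\in S_t:F^t_i(q)>\tau\}=\omega\big\}.$$
Each node receives a state $(i_t,\tau_t)\in[N]\times[-R,R]$, and labels each $v\in B_t$ by $\chi(v)=1[F^t_{i_t}(v)>\tau_t]$. The root state is uniform. At any other node $t$, let $\omega$ be the subset of $S_t$ that the parent labels 1, and proceed as follows.

* Keep the parent's index, unless it belongs to a pair updated at $t$. In that case choose $i_t$ uniformly from the pair.
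* Choose $\tau_t$ afresh, uniformly in $I^t_{i_t}(\omega)$.

The labels are consistent by construction. Every state is also uniformly distributed. To see this, note that among functions nondecreasing along a given order of $S_t$, the length of each interval is affine in the function. An update therefore replaces the two old lengths by two copies of their average.

Put $\rho(x,y)=2RN\Pr(\chi(x)\ne\chi(y))$. For $x,y\in B_t$ this equals $\sum_i|F^t_i(x)-F^t_i(y)|$. Hence $\rho\le N^2d$, and the pair $f_J\pm\zeta_J$ gives (a).

For (b), let $i$ be the index of $F_J$. Put $v_0=F_J(z)$ and $\eta=\min_{q\in S_t}|v_0-F_J(q)|$. For $\tau\in I^t_i(\omega)$, define
$$\psi(\tau)=\Pr\big(\chi(z)=1\mid i_t=i,\ \tau_t\in I^t_i(\omega)\big).$$
Under this conditioning, $\chi(y)$ and $\chi(z)$ are independent. Thus $\rho(y,z)\ge\int\min(\psi,1-\psi)$.

There is no update after $t$ on the path to $u$. So $\psi$ is obtained from $1[\tau<v_0]$ by repeatedly averaging over partitions into intervals. It is therefore nonincreasing, and has the same integral as that indicator. It is also constant on $(v_0-\eta,v_0+\eta)$. If this constant is at least $1/2$, then
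$$\int\min(\psi,1-\psi)\ge\int_{-R}^{v_0}(1-\psi)=\int_{v_0}^R\psi\ge\eta/2.$$
The other case is symmetric. ∎

### 4.2 Vertices far below an adhesion set

**Lemma 12.** *There is an $L_1$-pseudometric $\rho\le d$ such that $\rho(x,y)\ge c(k)\,d(x,S_t)$ whenever $x\in V_t$ and $y\notin V_t\setminus S_t$. One can take $c(k)=N^{-O(k^2)}$.*

*Proof.* Put
$$M=3k^2+2,\qquad\kappa=\frac1{384k(k+1)},\qquad\varepsilon=\frac\kappa{MN^2},\qquad K=8\varepsilon^{-2}.$$

*Lists.* Each node $t$ gets a list $L_t$ of at most $M$ nodes on its root path, in order of depth. The root's list contains only the root. For any other $t$, first append $t$ to the parent's list. Call an entry $b$, with predecessor $a$, *protected* if some $p,q\in S_t$ satisfy
$$d(p,S_b)\le Kd(p,q),\qquad d(p,q)\le Kd(p,S_a),\qquad Kd(p,S_b)<d(p,S_a).\tag{3}$$

One pair $(p,q)$ protects at most three entries. Indeed, suppose it protected $b_1,\dots,b_4$ in this order, and let $a$ be the predecessor of $b_4$. The distance from $p$ to $S_b$ is nonincreasing along the list, so
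$$d(p,S_a)\le d(p,S_{b_3})<K^{-2}d(p,S_{b_1})\le d(p,q)/K,$$
contrary to (3) for $b_4$.

So if the list now has $M+1$ entries, we can delete an unprotected entry other than the root and $t$. We delete one such entry, and this defines $L_t$.

*Jobs.* For each node $a$, the set $\{t:a\in L_t\}$ is connected and has top $a$. Let $\Phi_a$ consist of the functions
$$d(\cdot,S_a)\qquad\text{and}\qquad\phi_p=\big(2d(\cdot,S_a)-d(\cdot,p)\big)_+\quad(p\in S_a).$$
They are 3-Lipschitz and vanish on $S_a$. Make $\{t:a\in L_t\}$ a job with function $\frac1{3(k+1)}\sum_{\phi\in\Phi_a}\xi_\phi\phi$, where the $\xi_\phi$ are independent and uniform on $[0,1]$. Let $\rho\le MN^2d$ be given by Lemma 11. We rescale it at the end.

*Tests.* Fix $x,y,t$ as in the statement, with $r=d(x,S_t)>0$. Take a path from the root through $t$ to a node whose bag contains $x$. Name its nodes $0,\dots,n$ in order, so that $t$ is one of these integers. The numbers $\delta_i=d(x,S_i)$ are nonincreasing. Put $\delta_{n+1}=0$, so that $d(x,B_j)\le\delta_{j+1}$ for all $j\le n$.

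Call $(a,i,j)$ a *successful test* if $\max(a,t)\le i\le j\le n$, $a\in L_j$, $\delta_{j+1}\le\varepsilon\delta_i$, and
$$\text{for each }q\in S_i\text{, some }\phi\in\Phi_a\text{ has }|\phi(x)-\phi(q)|\ge\delta_i/2.\tag{4}$$

A successful test gives $\rho(x,y)\ge\kappa\delta_i$. To prove this, take $z\in B_j$ with $d(x,z)\le\varepsilon\delta_i$, and let $F$ be the function $F_J$ for the job of $a$. Given $q\in S_i$, the function in (4) has $|\phi(z)-\phi(q)|\ge\delta_i/4$. Conditionally on everything except $\xi_\phi$, the difference $F(z)-F(q)$ is uniform on an interval of length at least $\delta_i/(12(k+1))$. By a union bound, $\min_{q\in S_i}|F(z)-F(q)|\ge8\kappa\delta_i$ with probability at least $1/2$. Lemma 11(b) gives $\rho(y,z)\ge2\kappa\delta_i$, while $\rho(x,z)\le\kappa\delta_i$.

Put $r_s=\varepsilon^sr$. It remains to find a successful test with $\delta_i\ge r_{2M+4}$. Suppose there is none. Condition (4) always holds when $a=i$, so
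$$i\ge t,\quad\delta_i\ge r_{2M+4},\quad i\in L_j\quad\Longrightarrow\quad\delta_{j+1}>\varepsilon\delta_i.\tag{5}$$
The root is never deleted and $\delta_{n+1}=0$, so $t\ne0$.

*A surviving entry and its successor.* Let $n_s\ge t$ be the last index with $\delta_{n_s}\ge r_s$. Call an entry *old* if it is less than $t$. The number of old entries in $L_{n_s}$ is nonincreasing in $s$, and lies between 1 and $M$. So for some $s\in\{4,6,\dots,2M+2\}$, the lists $L_{n_s}$ and $L_{n_{s+2}}$ have the same old entries.

Let $a$ be the last of these, and let $b\ge t$ be its successor in $L_{n_s}$. Then $\delta_a\ge r$ and $\delta_b\ge r_s$. By (5), $\delta_b<r_{s-1}$ and $b\notin L_{n_{s+1}}$. So $b$ is deleted at some node $u$ with $n_s<u\le n_{s+1}$. At that moment its predecessor is still $a$, and $r_{s+1}\le\delta_u<r_s$.

Let $p\in S_u$ be nearest to $x$. We claim that some $q\in S_u$ satisfies
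$$\delta_u/4\le d(p,q)\le6\delta_a.\tag{6}$$
Otherwise each $q\in S_u$ is either *near*, with $d(p,q)<\delta_u/4$, or *far*, with $d(p,q)>6\delta_a$. A shortest path from $x$ to $S_a$ meets $S_u$ at some $v$. This vertex is near, since $d(p,v)\le2\delta_a$, and it satisfies $d(v,S_a)\le\delta_a-\delta_u$. We now check (4) with $i=u$.

* If $q$ is near, then $d(q,S_a)\le\delta_a-\delta_u/2$. Use $d(\cdot,S_a)$.
* If $q$ is far and $d(q,S_a)\ge2\delta_a$, use $d(\cdot,S_a)$ again.
* If $q$ is far and $d(q,S_a)<2\delta_a$, let $p'\in S_a$ be nearest to $x$. Then $d(q,p')>4\delta_a$, so $\phi_{p'}(q)=0$, whereas $\phi_{p'}(x)=\delta_a$.

Thus $(a,u,n_{s+2})$ would be a successful test. This proves (6).

We now have $d(p,S_b)\le\delta_u+\delta_b\le2r_{s-1}$ and $d(p,S_a)\ge\delta_a/2\ge r/2$. With (6), these give the first two inequalities of (3). The third follows from $2Kr_{s-1}=16\varepsilon^{s-3}r<r/2$. So $b$ was protected when it was deleted, a contradiction.

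The lemma follows with $c(k)=\kappa\varepsilon^{2M+4}/(MN^2)$. ∎

### 4.3 Proof of Proposition 10

*Pairs in one bag.* Call a node $t$ *$j$-active* if two vertices of $S_t$ have distance in $[2^{j-1},2^{j+2}]$. The root is never active. For each $j$, make every component of the set of $j$-active nodes a job. Each node lies in at most $2k^2$ jobs.

For such a job, with top $a$, take a padded partition $P$ of diameter $2^{j-1}$ and independent fair bits $\xi$ for its parts. Give the job the function
$$\zeta(x)=\xi_{P(x)}\,d\big(x,(V\setminus P(x))\cup S_a\big).$$
Let $\rho_1$ be given by Lemma 11.

Let $x,y\in B_t$ with $2^j\le r=d(x,y)<2^{j+1}$. If a node $u$ is not $j$-active, then $x$ or $y$ is farther than $r/4$ from $S_u$. So if $t$ is not $j$-active, (2) gives $\rho_0(x,y)\ge c_0r/4$.

Otherwise, let $a$ be the top of the scale-$j$ job containing $t$, and let $u$ be the parent of $a$. Put $\gamma=c_0/32$.

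* If $x$ or $y$ is at distance at least $\gamma r$ from $S_a$, Lemma 11(a) gives $\rho_1(x,y)\ge\frac14\min(\gamma,\frac1{4\beta})\,r$.
* If not, take $x',y'\in S_a\subseteq B_u$ within $\gamma r$ of $x,y$. Since $u$ is not $j$-active, one of $x',y'$ is at distance at least $r/8$ from $S_u$. By (2), $\rho_0(x,y)\ge c_0r/8-2\gamma r=c_0r/16$.

Rescaling $\rho_0+\rho_1$ gives $\rho_2\le d$ with $\rho_2\ge c_2d$ on every bag, where $c_2=c_2(h,k,c_0)$.

*General pairs.* Let $r=d(x,y)$. Choose nodes whose bags contain $x$ and $y$, and let $u$ be their lowest common ancestor. If both points are within $c_2r/8$ of $B_u$, the triangle inequality gives $\rho_2(x,y)\ge c_2r/2$.

Otherwise, say $d(x,B_u)>c_2r/8$. Let $t$ be the child of $u$ in the direction of $x$. Then $x\in V_t$, $y\notin V_t\setminus S_t$ and $d(x,S_t)>c_2r/8$, so Lemma 12 separates the pair. The sum of $\rho_2$ and the pseudometric of Lemma 12 gives the embedding. ∎

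## 5. Large cliques on a surface

**Lemma 13.** *For every $g$ there is $k$ such that every graph $H$ of Euler genus at most $g$ has a tree decomposition with the following properties. Call a bag small if it has at most $k$ vertices.*

1. *All adhesion sets have at most $k$ vertices.*
2. *Every clique with at least four vertices lies in a small bag.*
3. *Every other bag has a torso of Euler genus at most $k$, and at most one incident adhesion set with more than three vertices.*

*Proof.* Assume that $H$ is simple and has more than four vertices. If it has a separating clique of size at most three, apply induction to the two sides, and join the decompositions at bags containing that clique. So assume there is no such clique.

Embed $H$ in a surface $\Sigma$ of Euler genus at most $g$. Let $Z$ be the set of vertices that lie on noncontractible triangles.

*Every $K_4$ has all its vertices in $Z$.* Otherwise the three triangles through one of its vertices are contractible. They generate its fundamental group, so this $K_4$ lies in a disc. Each of its complementary regions is then bounded by a triangle. A component of $H-V(K_4)$ therefore has at most three neighbours, and these form a separating clique.

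*Claim. There is $n=n(g)$ such that every $n$-element set $W\subseteq Z$ is split by some $X\subseteq Z$ with $|X|\le6$. Here "split" means that the components of $H-X$ can be divided into two groups, each containing at least seven vertices of $W$.*

Choose a noncontractible triangle through each vertex of $W$. By the sunflower lemma, if $n$ is large, we can find any desired number of these triangles $T_i$ whose vertex sets pairwise intersect in the same set $C$, with $|C|\le2$. We may assume that each $T_i\setminus C$ contains a vertex $w_i\in W$.

Let $P_i$ be the curve $T_i$ with $C$ removed. If $|C|=2$, also remove the common edge. The $P_i$ are disjoint closed curves or proper arcs in the connected surface $\Sigma\setminus C$. Form the dual multigraph, with a vertex for each complementary region and an edge for each $P_i$. It is connected, and it has two further properties.

* Its cycle rank is at most $\dim H_1(\Sigma\setminus C;\mathbb Z_2)\le g+1$. Indeed, fix a spanning tree. Each fundamental cycle gives a closed curve that crosses its own non-tree $P_i$ once and crosses no other non-tree $P_j$. These curves are homologically independent.
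* It has at most $g$ vertices of degree one. Such a region is cut off by a single $P_i$. This forces $|C|\le1$, since an arc between two different punctures does not separate. The region is thus one side of a noncontractible triangle and has positive Euler genus, and these regions are disjoint.

The dual is therefore a subdivision of a multigraph with $O(g+1)$ edges. With enough triangles, it contains a path with nine edges, say $P_1,\dots,P_9$, whose inner vertices have degree two. Then $X=V(T_1\cup T_9)$ separates $w_2,\dots,w_8$ from all $w_i$ with $i>9$. This proves the claim.

Let $H^*$ be obtained from $H[Z]$ by making the neighbourhood of each component of $H-Z$ a clique. Since $X\subseteq Z$, the claim also holds in $H^*$.

We show by induction on $|Z'|$ that, for $W\subseteq Z'\subseteq Z$ with $|W|\le n$, the graph $H^*[Z']$ has a tree decomposition with bags of size at most $n+6$, one of which contains $W$. If $|Z'|\le n$, use a single bag. Otherwise enlarge $W$ to size $n$, and take $X$ and the two sides $Z_1,Z_2$ from the claim. Put $X'=X\cap Z'$. Apply induction to each $(Z'\cap Z_i)\cup X'$, with the set $(W\cap Z_i)\cup X'$, which has at most $n-1$ elements. Join the two decompositions through the bag $W\cup X'$.

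Finally, take such a decomposition of $H^*$. For each component of $H-Z$, add a leaf bag consisting of the component and its neighbourhood, attached to a bag containing that neighbourhood. Its torso is a subgraph of $H$ with at most $\binom{n+6}2$ extra edges, so it has bounded Euler genus. Every clique of size at least four lies in $H^*$, and hence in a small bag. ∎

## 6. Proof of Theorem 1

All constants in this section depend only on $g$. Give $G$ positive lengths.

**Refining the decomposition.** Replace each non-exceptional node by the decomposition of its torso from Lemma 13. Join neighbouring decompositions at bags containing the original adhesion set, using small bags when that set has at least four vertices. Discard empty bags.

Exceptional torsos exclude a fixed clique minor, so their adhesion sets also have bounded size. Hence, for some $k$, all adhesion sets have at most $k$ vertices, and each node is of one of three types:

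* *small*, with at most $k$ vertices in its bag;
* *embedded*, as in Lemma 13(3);
* *exceptional*, with at most $g$ such nodes on any root–leaf path.

Join every two vertices of each adhesion set by an edge whose length is their distance. This does not change $d$. Each bag now induces its torso, and the metric of that torso is the restriction of $d$. The new graph is a clique-sum of $K_h$-minor-free graphs for some $h=h(g)$, so it is $K_h$-minor-free. By Proposition 10, it suffices to construct $\rho_0$ satisfying (2).

**Step 1: embedded bags.** We construct cut measures $\mu_t$ on the bags, from the root down. They will satisfy $\rho_{\mu_t}\le d$, and adjacent ones will have the same trace on their adhesion set. This trace will always be a tree measure.

Suppose the trace on $S_t$ is $\mu_\pi$, with $\pi$ 1-Lipschitz. At the root it is zero.

* If $t$ is small or exceptional, extend $\pi$ to $B_t$ by (T1), and let $\mu_t$ be the resulting tree measure.
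* If $t$ is embedded, let $A$ be the union of $S_t$ and the incident adhesion set of size greater than three, if there is one. Extend $\pi$ to $A$ and apply Proposition 4. The resulting $\mu_t$ is $c$-faithful off a set $X_t\supseteq S_t$ of bounded size. Each child's adhesion set either lies in $A$ or has at most three vertices. By (T2), the trace on it is a tree measure in both cases.

These measures glue in the standard way (see [CKR]). Divide the weight of each cut equally between its two $\{0,1\}$-labellings. Add equal weights to the two constant labellings, so that all bags have the same total weight. The marginals on adhesion sets now agree, and we sample each bag conditionally on its parent. This gives an $L_1$-pseudometric $\rho'\le d$ on $V$ that equals $\rho_{\mu_t}$ on every $B_t$.

**Step 2: exceptional bags.** For an exceptional node $t$, take a random function on $B_t$ with $d/g\le\rho\le d$. Multiply it by a fair sign, so that its mean is zero. Lemma 5 gives a random function $F_t$ on $B_t$ that vanishes on $X_t:=S_t$ and is $c$-faithful off $X_t$, after decreasing $c$ if necessary.

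Set $F_t=0$ outside $V_t$. For each child $u$, extend $F_t$ from $S_u$ to $V_u$ with the same Lipschitz constant. The expectation of this constant is at most $k^2$, by summing over the pairs in $S_u$.

An edge in a given bag is affected only by the exceptional nodes on that bag's root path. So $\rho''=\sum_t\rho_{F_t}$ satisfies $\rho''\le gk^2d$.

**Step 3: the remaining pairs in a bag.** For small nodes put $X_t=B_t$. For every $t$ and all $x,y\in B_t$, we now have
$$(\rho'+\rho'')(x,y)\ge c\,d(x,y)\quad\text{whenever}\quad d(x,y)\le c\,d(x,X_t).$$

Make each singleton $\{t\}$ a job. Choose its function uniformly from the following $|X_t|+1$ options, all of which are 1-Lipschitz and vanish on $S_t$:

* the function of Lemma 3(b), with $Z=X_t$ and $K=1/c$;
* the functions $\big(d(p,S_t)-d(p,\cdot)\big)_+$, for $p\in X_t$.

Let $x,y\in B_t$ with $d(x,X_t)<d(x,y)/c$, and put $\sigma=\min(d(x,y),d(x,S_t))$. If $d(x,X_t)\ge\sigma/4$, the first option separates the pair by a constant multiple of $\sigma$. Otherwise take $p\in X_t$ with $d(p,x)<\sigma/4$. Its function separates the pair by at least
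$$\min\big(d(p,S_t),d(p,y)\big)-d(p,x)\ge\sigma/2.$$
Lemma 11(a) thus gives $\rho'''\le N^2d$ that separates each such pair by a constant multiple of $\sigma$.

A rescaling of $\rho'+\rho''+\rho'''$ satisfies (2), and Proposition 10 completes the proof. ∎

**The explicit treewidth bound.** If all bags have at most $k$ vertices, only Step 3 and Section 4 are needed, with $h=k+1$. Every loss is then $N^{O(1)}$, except for the factor $N^{O(k^2)}$ in Lemma 12. Hence $c_1(G)\le2^{O(k^3\log k)}$ for $k\ge2$. This bound does not use Theorem P.
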